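\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\sm}{\setminus}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diver}{div}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[The $p$-harmonic measure in higher codimension]{The $p$-harmonic measure on uniformly rectifiable sets of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harmonic functions do not detect a set of dimension $d\le n-2$ in $\R^n$, but $p$-harmonic functions do as soon as $p>n-d$. Such a set therefore carries a $p$-harmonic measure, which comes from an operator that does not depend on the set.

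We prove that this measure is $A_\infty$-absolutely continuous with respect to the Hausdorff measure on every uniformly rectifiable set of dimension $d\le n-2$, in the full range $n-d<p<\infty$. To our knowledge, this was open even for Lipschitz curves in $\R^3$. We also characterize uniform rectifiability, in every codimension larger than one, by a Carleson measure estimate on a single $p$-harmonic function.

The proof compares the flux of the solution with the divergence free field that Feneuil used to study linear degenerate operators.
\end{abstract}

\maketitle

\noindent{\bf Key words.}
Uniform rectifiability, $p$-Laplacian, $p$-harmonic measure, $A_\infty$ weights, higher codimension, Carleson measures.

\tableofcontents

\section{Introduction}

\subsection{History and motivation}

F. and M. Riesz \cite{RR} proved that harmonic measure and arc length have the same null sets on a rectifiable Jordan curve of the plane, and Lavrent'ev \cite{Lv} made this quantitative for chord-arc curves. The quantitative property, now called $A_\infty$, was obtained in $\R^n$ by Dahlberg \cite{Da} for Lipschitz domains, and by David and Jerison \cite{DJ} and Semmes \cite{Se} for chord-arc domains. We know today that, up to connectivity, the relevant condition on a boundary of dimension $n-1$ is uniform rectifiability \cite{HM,AHMMT}.

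The theory has a nonlinear counterpart. A positive $p$-harmonic function that vanishes on a piece of the boundary has a Riesz measure, called its $p$-harmonic measure. Lewis and Nystr\"om proved that it is $A_\infty$ in Lipschitz domains \cite{LN1} and in chord-arc domains \cite{LN2}, and a converse was given in \cite{HLMN}.

What becomes of these theorems for a curve in $\R^3$, or for a set $\Gamma\subset\R^n$ of dimension $d\le n-2$? The Laplacian has to be replaced, and two replacements have been proposed.

David, Feneuil, and Mayboroda \cite{DFM1} use a linear operator whose coefficients are built from $\Gamma$ and blow up along it. They proved the $A_\infty$ property on Lipschitz graphs with small constant \cite{DFM2}. It was extended to all uniformly rectifiable sets by David and Mayboroda \cite{DM1} and, with a different method, by Feneuil \cite{Fe}. In these results the operator is adapted to the set: it involves a carefully chosen regularized distance to $\Gamma$.

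Lewis and Nystr\"om \cite{LN3} use instead the $p$-Laplacian with $p>n-d$, which is the same for all sets. The conformally invariant choice $p=n$ is even the same for all dimensions $d$. After works of Lindqvist \cite{Li} and Lundstr\"om \cite{Lu} on planes, they proved in \cite{LN3} a boundary Harnack inequality near Reifenberg flat sets with small constant. But as far as we know, the absolute continuity of the $p$-harmonic measure has remained open in higher codimension, even on Lipschitz graphs with small constant.

The usual tools are indeed missing. The Rellich identity behind \cite{LN1} relies on a direction that is transverse to the boundary, and no direction is transverse to the boundary of a thin tube. The proofs in \cite{DFM2,Fe} go through Carleson estimates for bounded solutions, and these carry information on the measure only because the equation is linear.

The present article proves the $A_\infty$ property on all uniformly rectifiable sets and for all $p>n-d$. We start from the main observation of \cite{Fe}: in higher codimension, the Newtonian field of $\Gamma$ is exactly divergence free outside $\Gamma$, and it differs from the field of a plane by a Carleson error. Neither property refers to an equation. We can thus use this field as a model for the nonlinear flux $|\nabla u|^{p-2}\nabla u$.

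\subsection{Main results}

Let $0<d<n-1$. A nonempty closed set $\Gamma\subset\R^n$ is $d$-Ahlfors regular if it is the support of a measure $\sigma$ such that
\begin{equation}\label{defAR}
C_\sigma^{-1}r^d\le\sigma(B(x,r))\le C_\sigma r^d\qquad\text{for }x\in\Gamma,\ r>0.
\end{equation}
Then $\sigma$ is comparable to the Hausdorff measure $\cH^d|_\Gamma$. We write
\[
\Omega:=\R^n\sm\Gamma,\qquad \delta(X):=\dist(X,\Gamma),\qquad m:=n-d>1,
\]
and we call \emph{boundary ball} an open ball centered on $\Gamma$.

When $d$ is an integer, a flat measure is a positive multiple of $\cH^d|_P$, where $P$ is an affine $d$-plane. Set
\[
\alpha(X,r):=r^{-d-1}\inf_{\nu}\ \sup_f\Big|\int f\,d\sigma-\int f\,d\nu\Big|,
\]
where $\nu$ is flat and $f$ is $1$-Lipschitz and vanishes outside $B(X,r)$. By a theorem of Tolsa \cite[Theorem 1.2]{Tol}, $\Gamma$ is uniformly rectifiable in the sense of David and Semmes \cite{DS} if and only if there is $C_0$ such that
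\begin{equation}\label{defUR}
\int_0^r\int_{B(x,r)}\alpha(y,s)^2\,d\sigma(y)\frac{ds}s\le C_0r^d\qquad\text{for }x\in\Gamma,\ r>0.
\end{equation}
Lipschitz graphs with any constant and Ahlfors regular curves are examples.

We fix $p\in(m,\infty)$ and we set
\[
\kappa:=\frac{p-m}{p-1}\in(0,1).
\]

\begin{definition}
A function $u$ is admissible in an open set $O\subset\R^n$ if it is continuous in $O$, vanishes on $\Gamma\cap O$, and is a positive weak solution of $\diver(|\nabla u|^{p-2}\nabla u)=0$ in $O\sm\Gamma$.
\end{definition}

The model is $u=\delta^\kappa$ when $\Gamma$ is a plane. An admissible function belongs to $W^{1,p}_{loc}(O)$ and is a weak subsolution in all of $O$ (see \cite{HKM}). Its \emph{$p$-harmonic measure} is the Radon measure $\mu$ on $\Gamma\cap O$ defined by
\[
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=-\int\varphi\,d\mu\qquad\text{for }\varphi\in C_0^\infty(O).
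\]

\begin{theorem}\label{Main1}
Let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $1\le d\le n-2$, and let $n-d<p<\infty$. There are $C,\vartheta>0$, that depend only on $n$, $d$, $p$, $C_\sigma$, and $C_0$, with the following property. If $B$ is a boundary ball and $u$ is admissible in $2B$, then for every Borel set $E\subset B$,
\begin{equation}\label{Ainfty}
\frac{\mu(E)}{\mu(B)}\le C\Big(\frac{\sigma(E)}{\sigma(B)}\Big)^{\vartheta}\qquad\text{and}\qquad\frac{\sigma(E)}{\sigma(B)}\le C\Big(\frac{\mu(E)}{\mu(B)}\Big)^{\vartheta}.
\end{equation}
Moreover, for $\sigma$-almost every $x\in B$,
\begin{equation}\label{density}
\frac{d\mu}{d\cH^d|_\Gamma}(x)=|\mathbb S^{m-1}|\lim_{X\to x}\delta(X)^{m-1}|\nabla u(X)|^{p-1}\in(0,\infty),
\end{equation}
where the limit is non-tangential, that is, $|X-x|/\delta(X)$ stays bounded.
\end{theorem}

The range of $p$ is optimal, since $\Gamma$ has zero $p$-capacity when $p\le n-d$. The statement is local, so it also covers bounded uniformly rectifiable sets and balls of radius at most $\diam\Gamma$: just add to $\Gamma$ a $d$-plane at distance $10\diam\Gamma$. In particular, Lavrent'ev's theorem holds for chord-arc curves in $\R^n$ and all $p>n-1$.

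We do not claim that \eqref{Ainfty} implies rectifiability. The Cantor sets of \cite{DJJ,CJT}, which have dimension less than $1$ in the plane and whose harmonic measure is comparable to the Hausdorff measure, suggest that it does not. The estimate behind Theorem \ref{Main1}, however, does have a converse.

\begin{definition}
We write $f\in CM$ if $f\in L^\infty(\Omega)$ and there is $C$ such that $\int_B|f|^2\delta^{-m}\le C\sigma(B)$ for all boundary balls $B$.
\end{definition}

Functions that are admissible in the whole of $\R^n$ always exist (see Section \ref{Sweak}); they are the Green functions with pole at infinity. Given such a function $u$, set $U:=u^{1/\kappa}$ and
\[
\cO_u(X):=\frac{\delta(X)}{U(X)}\ \inf_{c\in\R}\Big(\fint_{B(X,\delta(X)/4)}\big||\nabla U|-c\big|^2\Big)^{1/2}.
\]

\begin{theorem}\label{Main2}
Let $\Gamma$ be $d$-Ahlfors regular for a real number $0<d<n-1$, let $n-d<p<\infty$, and let $u$ be admissible in $\R^n$. Then $\cO_u\in CM$ if and only if $d$ is an integer and $\Gamma$ is uniformly rectifiable.
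\end{theorem}

Criteria of this type were found by David, Engelstein, and Mayboroda for regularized distances \cite{DEM}, and by David and Mayboroda \cite{DM2} and Feneuil and Li \cite{FL} for Green functions of linear operators adapted to $\Gamma$. In Theorem \ref{Main2}, the set enters the boundary value problem only through the condition $u=0$.

\subsection{Steps of the proof of Theorem \ref{Main1}}

The symbols $\lesssim$, $\eqsim$, and $O(\cdot)$ hide constants that depend only on $n,d,p,C_\sigma$, and on $C_0$ when \eqref{defUR} is assumed. A covering argument shows that if $B$ is a boundary ball of radius $r$, then
\begin{equation}\label{volume}
|\{X\in B:\ \delta(X)\le\epsilon\}|\lesssim\epsilon^mr^d\qquad\text{for }\epsilon>0.
\end{equation}
Hence, for each fixed $s\in[0,m)$,
\begin{equation}\label{power}
\int_{B(X,r)}\delta^{-s}\lesssim r^{n-s}\qquad\text{for }X\in\R^n,\ r>0.
\end{equation}
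We often use the cut-off function $\psi_\epsilon:=\min\{1,(\delta/\epsilon-1)_+\}$.

The first lemma gathers classical estimates. It is proved in Appendix \ref{App}.

\begin{lemma}\label{LemBasic}
Let $\Gamma$ be $d$-Ahlfors regular, $d<n-1$, and $p>m$. Let $B$ be a boundary ball of radius $r$, let $u$ be admissible in $2B$, and set $M:=\sup_Bu$. Then, in $\frac32B\sm\Gamma$,
\begin{itemize}
\item[(i)] $\delta|\nabla u|\lesssim u$,
\item[(ii)] $|\log(u/M)|\lesssim\log(3r/\delta)$,
\item[(iii)] $u\lesssim(\delta/r)^{\gamma_0}M$ for some $\gamma_0=\gamma_0(n,d,p,C_\sigma)>0$.
\end{itemize}
If $p\ge2$, we also have
\begin{itemize}
\item[(iv)] $\mu(B)\eqsim r^d\,(r^{-\kappa}M)^{p-1}$,
\item[(v)] $|\log(\mu(B')/\mu(B))|\lesssim\log(r/s)$ for every boundary ball $B'\subset\frac32B$ of radius $s\le r/2$.
\end{itemize}
\end{lemma}

From now on, unless we say otherwise, $\Gamma$ is uniformly rectifiable and $d\le n-2$. Thus $p>m\ge2$. For $\beta>0$, set $c_\beta:=\int_{\R^d}(1+|y|^2)^{-(d+\beta)/2}dy$ and
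\[
R_\beta(X):=\frac1{c_\beta}\int\frac{d\sigma(y)}{|X-y|^{d+\beta}},\qquad H_\beta(X):=\frac1{c_{\beta+1}}\int\frac{X-y}{|X-y|^{d+\beta+1}}\,d\sigma(y).
\]
By \eqref{defAR}, $R_\beta\eqsim\delta^{-\beta}$ and $|H_\beta|\lesssim\delta^{-\beta}$. Since $(d+\beta)c_{\beta+2}=\beta c_\beta$, we have $\nabla R_\beta=-\beta H_{\beta+1}$. We borrow the following result from \cite[Section 3]{Fe}, where $\theta$, $\rho$, and $N$ are called $c_X$, $\dist(X,P_X)$, and $N_X$.

\begin{lemma}[Feneuil]\label{LemFe}
There are measurable functions $\theta\eqsim1$, $\rho\eqsim\delta$, $a\ge0$, and a measurable unit vector field $N$ on $\Omega$, such that $a\in CM$ and, for each fixed $\beta\ge1$,
\[
R_\beta=\theta\rho^{-\beta}\big(1+O(a)\big),\qquad H_\beta=\theta\rho^{-\beta}\big(N+O(a)\big).
\]
The bounds on $a$ depend only on $n$, $d$, $C_\sigma$, and $C_0$.
\end{lemma}

The field at the center of \cite{Fe} is $H:=H_{m-1}$, whose kernel is $|X|^{-n}X$. It is locally integrable in $\R^n$, and
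\begin{equation}\label{divH}
\diver H=c_*\sigma\quad\text{in }\R^n,\qquad c_*:=|\mathbb S^{n-1}|/c_m.
\end{equation}
We look for a function $V$ whose $p$-flux is close to $H$. Set
\[
D:=\frac{R_1}{R_2},\qquad\Theta:=\frac{R_1^2}{R_2},\qquad V:=\frac1\kappa\,\Theta^{1/(p-1)}D^\kappa\eqsim\delta^\kappa.
\]
The factors $1+O(a)$ in Lemma \ref{LemFe} are bounded above and below, so their real powers have the same form. We get $\rho\nabla\log R_\beta=-\beta N+O(a)$ for $\beta=1,2$, and then
\begin{gather}
\nabla D=N+O(a),\qquad\rho\nabla\log\Theta=O(a),\label{expD}\\
(\kappa V)^{p-1}=\theta\rho^{p-m}\big(1+O(a)\big),\qquad\rho\nabla\log V=\kappa N+O(a).\label{expV}
\end{gather}
Given an admissible function $u$, we compare it with $V$, and its flux with $H$, by means of
\begin{equation}\label{defw}
w:=\log\frac uV,\qquad g:=\delta|\nabla w|,\qquad W:=e^{-(p-1)w}|\nabla u|^{p-2}\nabla u-H.
\end{equation}
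The function $g$ is unchanged when we multiply $u$ by a constant or rescale $\Gamma$ and $\sigma$.

In the next four lemmas, $B$ is a boundary ball and $u$ is admissible in $2B$. By Lemma \ref{LemBasic}(i), $g\lesssim1$ in $\frac32B$. The first one reduces Theorem \ref{Main1} to a Carleson estimate.

\begin{lemma}\label{LemEntropy}
Assume that $\int_Bg^2\delta^{-m}\le K\sigma(B)$. Let $k$ be the density with respect to $\sigma$ of the absolutely continuous part of $\mu$. Then
\[
\int_{\frac12B}\log^+\Big(\frac{\mu(B)}{k\,\sigma(B)}\Big)\,d\sigma\lesssim(1+K)\,\sigma(B).
\]
\end{lemma}

The link between $A_\infty$ and Carleson estimates on a logarithmic gradient goes back to Fefferman, Kenig, and Pipher \cite{FKP}, and it was applied to Green functions in \cite{BTZ}. Here it comes from an integration by parts against $H$. The main estimate of the article says that the assumption always holds.

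\begin{lemma}\label{LemCarl}
We have $\int_Bg^2\delta^{-m}\lesssim\sigma(B)$.
\end{lemma}

For linear operators, such a bound is proved in \cite{DFM3} with the help of the $A_\infty$ property. We have to go in the opposite direction. We use a decay of energy from one scale to the next, a scheme that David, Li, and Mayboroda \cite{DLM} applied to linear equations in a half-space. Our decay comes from the fact that $w$ almost solves a linear equation \emph{across} $\Gamma$, with the weight
\[
\varpi:=\delta^{2+\kappa-m}.
\]

\begin{lemma}\label{LemEq}
There is a measurable symmetric matrix function $\cA$, whose eigenvalues are comparable to $\varpi$, such that in $\frac32B\sm\Gamma$
\begin{equation}\label{Wsize}
|W|\lesssim(a+g)\,\delta^{1-m},\qquad|VW-\cA\nabla w|\lesssim(a+g^2)\,\delta^{1+\kappa-m}.
\end{equation}
If $\varphi$ is Lipschitz with compact support in $\frac32B\sm\Gamma$, then
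\begin{equation}\label{divW}
\int W\cdot\nabla\varphi=(p-1)\int\varphi\,(H+W)\cdot\nabla w.
\end{equation}
If $\varphi$ has compact support in $\frac32B$, is locally Lipschitz in $\Omega$, and $|\varphi|+\delta|\nabla\varphi|$ is bounded, then
\begin{equation}\label{divVW}
\Big|\int VW\cdot\nabla\varphi\Big|\lesssim\int(a+g^2)\,|\varphi|\,\delta^{\kappa-m}.
\end{equation}
\end{lemma}

This is a nonlinear substitute for the classical Doob transform, by which the quotient of two harmonic functions $u$ and $V$ solves $\diver(V^2\nabla(u/V))=0$. What matters is that the right-hand side of \eqref{divVW} contains $g^2$ and not $g$. We can absorb this term because $g$ is small most of the time.

\begin{lemma}\label{LemWeak}
For each $\eta>0$ there is $C_\eta=C_\eta(n,d,p,C_\sigma,C_0)$ such that
\[
\int_{\frac32B\cap\{g>\eta\}}\delta^{-m}\le C_\eta\,\sigma(B).
\]
\end{lemma}

Lemma \ref{LemWeak} is obtained by compactness, in the manner of \cite{DM2}. We prove Lemmas \ref{LemEq}, \ref{LemWeak}, \ref{LemCarl}, and \ref{LemEntropy} in Sections \ref{Seq} to \ref{Sent}, which end with Theorem \ref{Main1}. Theorem \ref{Main2} is proved in Section \ref{Sconv}.

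\section{Proof of Lemma \ref{LemEq}}\label{Seq}

Set $\cF(\zeta):=|\zeta|^{p-2}\zeta$ and $\xi:=\kappa^{-1}\rho\nabla w$, so that $|\xi|\eqsim g\lesssim1$ in $\frac32B$. By \eqref{expV},
\[
\nabla\log u=\frac\kappa\rho\big(N+\xi+O(a)\big).
\]
The map $\cF$ is locally Lipschitz because $p>2$, and $a$ is bounded. Hence
\[
H+W=V^{p-1}\cF(\nabla\log u)=\theta\rho^{1-m}\big(\cF(N+\xi)+O(a)\big).
\]
We subtract the expansion of $H$ given by Lemma \ref{LemFe} and get
\begin{equation}\label{expW}
W=\theta\rho^{1-m}\big(\cF(N+\xi)-N+O(a)\big).
\end{equation}
The map $\cF$ is smooth near the unit sphere, $\cF(N)=N$, and its differential at $N$ is the symmetric matrix $A:=I+(p-2)N\otimes N$. Since $\xi$ is bounded,
\begin{equation}\label{expW2}
W=\theta\rho^{1-m}\big(A\xi+O(a+g^2)\big).
\end{equation}
This proves \eqref{Wsize} with $\cA:=\kappa^{-1}V\theta\rho^{2-m}A$.

Let $\varphi$ be Lipschitz with compact support in $\frac32B\sm\Gamma$. We test the equation of $u$ with $e^{-(p-1)w}\varphi$ and find
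\[
\int(H+W)\cdot\nabla\varphi=(p-1)\int\varphi\,(H+W)\cdot\nabla w.
\]
By \eqref{divH}, $\int H\cdot\nabla\varphi=0$, and \eqref{divW} follows.

Next we apply \eqref{divW} to $V\varphi$:
\begin{equation}\label{bracket}
\int VW\cdot\nabla\varphi=\int V\varphi\,\big[(p-1)(H+W)\cdot\nabla w-W\cdot\nabla\log V\big].
\end{equation}
By Lemma \ref{LemFe}, \eqref{expV}, and \eqref{expW2},
\begin{align*}
(p-1)(H+W)\cdot\nabla w&=\kappa\theta\rho^{-m}\big((p-1)N\cdot\xi+O(a+g^2)\big),\\
W\cdot\nabla\log V&=\kappa\theta\rho^{-m}\big(AN\cdot\xi+O(a+g^2)\big).
\end{align*}
But $AN=(p-1)N$, so the terms that are linear in $\xi$ cancel in \eqref{bracket}. This gives \eqref{divVW} for our test function.

Finally, let $\varphi$ be as in the last part of the lemma, and apply what we just proved to $\psi_\epsilon\varphi$. We have $|VW|\lesssim\delta^{1+\kappa-m}$, so \eqref{volume} gives
\[
\int|VW|\,|\varphi|\,|\nabla\psi_\epsilon|\le C_{\varphi,B}\,\epsilon^\kappa\longrightarrow0.
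\]
The other terms converge by dominated convergence, because $\delta^{\kappa-m}$ is locally integrable. The lemma follows. \qed

\section{Proof of Lemma \ref{LemWeak}}\label{Sweak}

We need a compactness statement and a Liouville theorem. The first one does not use rectifiability.

\begin{lemma}\label{LemComp}
Let $d<n-1$ and $p>m$. Let $\Gamma_j$ and $\sigma_j$ satisfy \eqref{defAR} with a fixed constant, and $0\in\Gamma_j$. Let $u_j$ be admissible for $\Gamma_j$ in $B(0,r_j)$, where $r_j\to\infty$, and assume that $\sup_{B(0,1)}u_j$ stays between two positive constants. Then, along a subsequence:
\begin{itemize}
\item[(a)] $\sigma_j$ converges weakly to a $d$-Ahlfors regular measure $\sigma_\infty$ with support $\Gamma_\infty$, and $\dist(\cdot,\Gamma_j)\to\dist(\cdot,\Gamma_\infty)$ locally uniformly;
\item[(b)] $u_j$ converges in $C^1_{loc}(\R^n\sm\Gamma_\infty)$ to a function $u_\infty$ that is admissible for $\Gamma_\infty$ in $\R^n$;
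\item[(c)] the $p$-harmonic measure of $u_j$ converges weakly to that of $u_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is a standard consequence of \eqref{defAR}. By \eqref{volume}, there is a point of $B(0,1)$ at distance $\gtrsim1$ from $\Gamma_j$. We use Lemma \ref{LemBasic}(ii) at this point, for the balls $B(0,1)$ and $B(0,R)$. It shows that, for fixed $R\geq1$ and large $j$, $\sup_{B(0,R)}u_j$ stays between two positive constants. Then (ii) bounds $\log u_j$ on compact subsets of $\R^n\sm\Gamma_\infty$, and (iii) gives $u_j\le C_R\dist(\cdot,\Gamma_j)^{\gamma_0}$ in $B(0,R)$. Part (b) now follows from the interior $C^{1,\gamma}$ estimates for $p$-harmonic functions \cite{Le}.

By the Caccioppoli inequality, the fluxes $\cF(\nabla u_j)$ are bounded in $L^{p/(p-1)}_{loc}(\R^n)$. They converge almost everywhere, hence in $L^1_{loc}(\R^n)$, and (c) follows.
\end{proof}

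In particular, every $\Gamma$ carries a function that is admissible in $\R^n$. Assume that $0\in\Gamma$, solve the Dirichlet problem in the regular domain $B(0,j)\sm\Gamma$ with boundary values $\delta$, normalize, and apply the lemma.

Since $m\ge2$ and $0<\kappa<1$, we have $|2+\kappa-m|<m$. So \eqref{power} shows that $\varpi$ is a Muckenhoupt $A_2$ weight on $\R^n$, and the theory of Fabes, Kenig, and Serapioni applies (see \cite{FKS} and \cite[Chapters 3, 6, and 15]{HKM}). We record what we need. The space $W^{1,2}(B',\varpi)$ is the completion of the Lipschitz functions on $B'$ for the weighted Sobolev norm, and the averages below are taken with respect to $\varpi\,dX$.

\begin{proposition}\label{PropFKS}
Let $\cA$ be a measurable symmetric matrix function with eigenvalues comparable to $\varpi$. There are $\gamma,q>0$, that depend only on the ellipticity and $A_2$ constants and on $n$, such that for every ball $B'\subset\R^n$:
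\begin{itemize}
\item[(a)] if $h\ge0$ is a weak supersolution of $-\diver\cA\nabla$ in $2B'$, then
\[
\Big(\fint_{B'}h^q\Big)^{1/q}\lesssim\operatorname*{ess\,inf}_{B'}h;
\]
\item[(b)] if $h\in W^{1,2}(B',\varpi)$ is a weak solution in $B'$ and $0<\tau\le\frac14$, then
\[
\tau^2\fint_{\tau B'}|\nabla h|^2\lesssim\tau^{2\gamma}\fint_{B'}|\nabla h|^2.
\]
\end{itemize}
\end{proposition}

Part (a) is the weak Harnack inequality. Part (b) combines the Caccioppoli inequality, the H\"older estimate, and the Poincar\'e inequality.

Let us also observe that, if $u$ is admissible in $2B$,
\begin{equation}\label{wSob}
w\in W^{1,2}(\tfrac32B,\varpi).
\end{equation}
Indeed, $\psi_\epsilon w$ is Lipschitz on $\frac32B$ and $|\nabla w|^2\varpi\lesssim\delta^{\kappa-m}$ is integrable there. By Lemma \ref{LemBasic}(ii), $w$ grows at most logarithmically near $\Gamma$, so $\int_{\frac32B}w^2|\nabla\psi_\epsilon|^2\varpi$ tends to $0$ at least as fast as $\epsilon^\kappa\log^2\epsilon$. Thus $\psi_\epsilon w\to w$ in norm.

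The next result can also be deduced from \cite{LN3}. We give a proof based on Lemma \ref{LemEq}.

\begin{lemma}\label{LemLiou}
If $\Gamma$ is a $d$-plane and $u$ is admissible in $\R^n$, then $u=c\,\delta^\kappa$ for some $c>0$.
\end{lemma}

\begin{proof}
Write $X=(x,t)\in\R^d\times\R^m$, with $\Gamma=\{t=0\}$, and take $\sigma=\cH^d|_\Gamma$. Then Lemma \ref{LemFe} holds with $\theta=1$, $\rho=|t|$, $N=t/|t|$, and $a=0$. Also $V=|t|^\kappa/\kappa$.

We first show that $w$ is bounded. In the region $Z:=\{|x|<1,\ 0<|t|<t_0\}$, with $t_0$ small, consider
\[
v_\pm(x,t):=F_\pm(|t|)\mp|x|^2,\qquad F_\pm(s):=s^\kappa\pm s.
\]
We have $F_\pm'\eqsim|t|^{\kappa-1}$ and $|F''_\pm|\lesssim|t|^{\kappa-2}$. So the $x$-component of the unit vector $e:=\nabla v_\pm/|\nabla v_\pm|$ is $O(|t|^{1-\kappa})$, and
\begin{align*}
\Delta v_\pm+(p-2)\nabla^2v_\pm\,e\cdot e&=(p-1)F_\pm''+\frac{m-1}{|t|}F_\pm'+O(|t|^{-\kappa})\\
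&=\pm\frac{m-1}{|t|}+O(|t|^{-\kappa}).
\end{align*}
The left-hand side has the sign of the $p$-Laplacian of $v_\pm$. We fix $t_0$ so small that $v_+$ is a subsolution in $Z$, $v_-$ is a supersolution in $Z$, and $F_+(t_0)\le1$.

Let $M:=\sup_{B(0,2)}u$. On the part of $\partial Z$ where $|t|=t_0$, we have $u\eqsim M$ by Lemma \ref{LemBasic}(ii), $v_+\le1$, and $v_-\gtrsim1$. Where $|x|=1$, we have $v_+\le0$ and $v_-\ge1$. Where $t=0$, we have $v_+\le0=u\le v_-$. The comparison principle gives $C^{-1}Mv_+\le u\le CMv_-$ in $Z$. In particular $u(0,t)\eqsim M|t|^\kappa$ for $|t|<t_0$. After a translation and a dilation, this reads
\[
\frac{u(x,t)}{|t|^\kappa}\eqsim R^{-\kappa}\sup_{B((x,0),2R)}u\qquad\text{whenever }R>|t|/t_0.
\]
For two given points and $R$ large, the right-hand sides are comparable by Lemma \ref{LemBasic}(ii). So $w$ is bounded.

Since $a=0$, \eqref{expW} gives the exact formula $VW=\mathcal B\nabla w$, where
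\[
\mathcal B:=\kappa^{-2}\varpi\int_0^1\nabla\cF(N+s\xi)\,ds.
\]
This matrix is symmetric. Its eigenvalues are comparable to $\varpi\int_0^1|N+s\xi|^{p-2}ds$, hence to $\varpi$, because $|\xi|\lesssim1$. Let $\varphi\in C_0^\infty(\R^n)$ be nonnegative and let $\lambda>0$. We use \eqref{divVW} with the test function $e^{\pm\lambda w}\varphi$ and obtain
\[
\frac1\lambda\int\mathcal B\nabla(e^{\pm\lambda w})\cdot\nabla\varphi\le(C-C^{-1}\lambda)\int e^{\pm\lambda w}\varphi\,|\nabla w|^2\varpi.
\]
Fix $\lambda\ge C^2$. By \eqref{wSob}, the two functions
\[
h_\pm:=\sup_\Omega e^{\pm\lambda w}-e^{\pm\lambda w}
\]
are nonnegative weak supersolutions of $-\diver\mathcal B\nabla$ in $\R^n$, and their essential infimum is $0$. By Proposition \ref{PropFKS}(a), the weighted average of $h_+^q+h_-^q$ on $B(0,R)$ tends to $0$ as $R\to\infty$. If $w$ were not constant, $h_+^q+h_-^q$ would be bounded below by a positive number. So $w$ is constant.
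\end{proof}

\begin{proof}[Proof of Lemma \ref{LemWeak}]
We claim that there is $L=L(\eta,n,d,p,C_\sigma)\ge2$ such that $g(X)\le\eta$ whenever
\begin{equation}\label{good}
u\text{ is admissible in }B(X,L\delta(X))\quad\text{and}\quad\alpha(X,L\delta(X))\le L^{-d-2}.
\end{equation}
Suppose not. Then we have counterexamples $\Gamma_j,\sigma_j,u_j,X_j$ with $L=j$. We normalize them so that $0\in\Gamma_j$, $|X_j|=\dist(X_j,\Gamma_j)=1$, and $\sup_{B(0,1)}u_j=1$. We apply Lemma \ref{LemComp}, and we may assume that $X_j\to X_\infty\notin\Gamma_\infty$.

There are flat measures $\nu_j$ such that $|\int f\,d\sigma_j-\int f\,d\nu_j|\le2/j$ for all $1$-Lipschitz functions $f$ supported in $B(0,j-1)$. So $\sigma_\infty$ is a nonzero weak limit of flat measures, and it is flat. By Lemma \ref{LemLiou}, $u_\infty$ is a multiple of $\dist(\cdot,\Gamma_\infty)^\kappa$. The tails of the integrals that define $R_1$, $R_2$, and their gradients are uniformly small, so $V_j$ converges in $C^1$ near $X_\infty$, also to a positive multiple of $\dist(\cdot,\Gamma_\infty)^\kappa$. Hence $g_j(X_j)\to0$. This contradiction proves the claim.

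Let $r$ be the radius of $B$, and set $S:=\{X\in\frac32B:\ 0<L\delta(X)\le r/2\}$. The integral of $\delta^{-m}$ on $\frac32B\sm S$ is $\lesssim L^mr^d$. For $X\in S$, the first condition in \eqref{good} holds, so
\[
\int_{S\cap\{g>\eta\}}\delta^{-m}\le L^{2d+4}\int_S\alpha(X,L\delta(X))^2\,\delta(X)^{-m}\,dX.
\]
If $y\in\Gamma\cap B(X,2\delta(X))$ and $2L\delta(X)\le s\le4L\delta(X)$, then $B(X,L\delta(X))\subset B(y,s)$, and so $\alpha(X,L\delta(X))\le4^{d+1}\alpha(y,s)$. We average over these pairs $(y,s)$ and use Fubini's theorem. For a given pair, the points $X$ involved satisfy $|X-y|\eqsim\delta(X)\eqsim s/L$. Therefore
\[
\int_S\alpha(X,L\delta(X))^2\,\delta(X)^{-m}\,dX\lesssim\int_0^{2r}\int_{2B}\alpha(y,s)^2\,d\sigma(y)\frac{ds}s\lesssim r^d
\]
by \eqref{defUR}. The lemma follows.
\end{proof}

\section{Proof of Lemma \ref{LemCarl}}\label{Scarl}

The right-hand side of \eqref{divVW} is handled with a Hardy inequality. Inequalities of this kind are well known for thin sets, and the proof is short in our case. The function $\varphi$ is not required to vanish on $\Gamma$.

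\begin{lemma}\label{LemHardy}
If $\varphi$ is Lipschitz with compact support in $\R^n$, then
\[
\int\varphi^2\delta^{\kappa-m}\lesssim\int|\nabla\varphi|^2\varpi.
\]
\end{lemma}

\begin{proof}
Fix $s\in(1,m)$ and $X\in\Omega$. We cut $\R^n$ into $B(X,\delta(X)/2)$ and dyadic annuli around this ball, and \eqref{power} gives
\begin{equation}\label{Schur}
\int|X-Y|^{1-n}\delta(Y)^{-s}\,dY\lesssim\delta(X)^{1-s}.
\end{equation}
We have $|\varphi(X)|\lesssim\int|X-Y|^{1-n}|\nabla\varphi(Y)|\,dY$. By the Cauchy--Schwarz inequality and \eqref{Schur} with $s=1+\kappa/2$,
\[
\varphi(X)^2\lesssim\delta(X)^{-\kappa/2}\int|X-Y|^{1-n}|\nabla\varphi(Y)|^2\delta(Y)^{1+\kappa/2}\,dY.
\]
We multiply by $\delta(X)^{\kappa-m}$, integrate in $X$, and use \eqref{Schur} with $s=m-\kappa/2$. The resulting power of $\delta(Y)$ is $2+\kappa-m$, as desired.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemCarl}]
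We may assume that $B$ has radius $1$. Let $y\in\Gamma\cap\frac54B$ and $0<s\le\frac14$, so that $B':=B(y,s)\subset\frac32B$. For a function $f$, set
\[
I_f(y,s):=s^{-d-\kappa}\int_{B'}f^2\delta^{\kappa-m}.
\]
Since $\int_{B'}\varpi\eqsim s^{d+\kappa+2}$, the quantity $I_{\delta|\nabla h|}(y,s)$ is comparable to $s^2$ times the weighted average of $|\nabla h|^2$ on $B'$. Also $I_g(y,s)\lesssim1$ by \eqref{power}.

Let $\varphi$ be Lipschitz with compact support in $B'$. By \eqref{Wsize}, \eqref{divVW}, and Lemma \ref{LemHardy},
\begin{equation}\label{almost}
\begin{split}
\Big|\int\cA\nabla w\cdot\nabla\varphi\Big|&\lesssim\int(a+g^2)\big(\delta|\nabla\varphi|+|\varphi|\big)\delta^{\kappa-m}\\
&\lesssim\Big(\int_{B'}(a+g^2)^2\delta^{\kappa-m}\Big)^{1/2}\Big(\int|\nabla\varphi|^2\varpi\Big)^{1/2}.
\end{split}
\end{equation}
By density, the final bound holds for all $\varphi\in W_0^{1,2}(B',\varpi)$.

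Thanks to \eqref{wSob}, there is a weak solution $h$ of $\diver\cA\nabla h=0$ in $B'$ such that $v:=w-h\in W^{1,2}_0(B',\varpi)$. It minimizes the energy, so $I_{\delta|\nabla h|}(y,s)\lesssim I_g(y,s)$. Moreover $\int\cA\nabla v\cdot\nabla v=\int\cA\nabla w\cdot\nabla v$, so \eqref{almost} gives $I_{\delta|\nabla v|}(y,s)\lesssim I_{a+g^2}(y,s)$. We apply Proposition \ref{PropFKS}(b) to $h$ and obtain, for $0<\tau\le\frac14$,
\[
I_g(y,\tau s)\le C\tau^{2\gamma}I_g(y,s)+C\tau^{-d-\kappa}I_{a+g^2}(y,s).
\]
Since $g$ is bounded, $g^2\le\eta g+C\one_{\{g>\eta\}}$ for every $\eta>0$. We choose first $\tau$ and then $\eta$ small enough, and we get
\begin{equation}\label{decay}
I_g(y,\tau s)\le\tfrac12I_g(y,s)+CI_f(y,s),\qquad f:=a+\one_{\{g>\eta\}}.
\end{equation}

Set $s_j:=\tau^j/4$. We iterate \eqref{decay} and sum, to find
\begin{equation}\label{summed}
\sum_{j\ge0}I_g(y,s_j)\lesssim1+\sum_{j\ge0}I_f(y,s_j).
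\end{equation}
We integrate \eqref{summed} over $y\in\frac54B$ with respect to $\sigma$. On the right-hand side, Fubini's theorem gives
\begin{align*}
\sum_j\int_{\frac54B}I_f(y,s_j)\,d\sigma(y)&\lesssim\int_{\frac32B}f(X)^2\delta(X)^{\kappa-m}\sum_{j:\,s_j>\delta(X)}s_j^{-\kappa}\,dX\\
&\lesssim\int_{\frac32B}f^2\delta^{-m}\lesssim1,
\end{align*}
by Lemmas \ref{LemFe} and \ref{LemWeak}. For the left-hand side, let $X\in B$ satisfy $0<\delta(X)\le\frac18$, and pick $j$ such that $2\delta(X)\le s_j<2\delta(X)/\tau$. The ball $B(X,s_j)$ is contained in $\frac54B$, and its $\sigma$-measure is $\gtrsim\delta(X)^d$. So
\[
\int_{B\cap\{\delta\le1/8\}}g^2\delta^{-m}\lesssim\sum_j\int_{\frac54B}I_g(y,s_j)\,d\sigma(y)\lesssim1.
\]
On the rest of $B$, the function $g^2\delta^{-m}$ is bounded. The lemma follows.
\end{proof}

\section{Proof of Lemma \ref{LemEntropy} and Theorem \ref{Main1}}\label{Sent}

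So far we have only used that $H$ is divergence free in $\Omega$. We now use that its divergence in $\R^n$ is a multiple of $\sigma$.

\begin{proof}[Proof of Lemma \ref{LemEntropy}]
We may assume that $B$ has radius $1$ and that $\sup_Bu=1$. By Lemma \ref{LemBasic}, $\mu(B)\eqsim1\eqsim\sigma(B)$ and $|w|\lesssim\log(3/\delta)$ in $\frac32B$. Take a smooth function $\chi$ supported in $\frac34B$, such that $0\le\chi\le1$, $\chi=1$ on $\frac12B$, and $|\nabla\chi|\lesssim1$. Let $0<\epsilon<1/100$. By \eqref{volume},
\begin{equation}\label{layers}
\int_B\delta^{1-m}\log(3/\delta)+\frac1\epsilon\int_{B\cap\{\delta\le2\epsilon\}}\delta^{1-m}\lesssim1.
\end{equation}

We use \eqref{divW} with $\varphi=\chi\psi_\epsilon$. Its left-hand side is $O(1)$, by \eqref{layers} and because $|W|\lesssim\delta^{1-m}$. Next, $|W\cdot\nabla w|\lesssim(a^2+g^2)\delta^{-m}$ by \eqref{Wsize}. Since $a\in CM$, we deduce that
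\begin{equation}\label{Hw}
\Big|\int\chi\psi_\epsilon\,H\cdot\nabla w\Big|\lesssim1+K.
\end{equation}

We want to integrate by parts in \eqref{Hw}, so we smooth $w$ near $\Gamma$. For $y\in\Gamma\cap B$, set
\[
k_\epsilon(y):=\frac{\mu(B(y,4\epsilon))}{\sigma(B(y,4\epsilon))},\qquad\ell_\epsilon(y):=\frac{\log k_\epsilon(y)}{p-1}.
\]
Parts (ii) and (iv) of Lemma \ref{LemBasic}, applied to $B(y,4\epsilon)$, give
\begin{equation}\label{wlocal}
|w-\ell_\epsilon(y)|\lesssim\log(12\epsilon/\delta)\qquad\text{in }B(y,4\epsilon)\sm\Gamma.
\end{equation}
The right-hand side has a bounded average on $B(y,4\epsilon)$. So if $\overline w$ is the convolution of $w$ with a standard mollifier supported in $B(0,\epsilon)$, then
\begin{equation}\label{wbar}
|\overline w-\ell_\epsilon(y)|+\epsilon|\nabla\overline w|\lesssim1\qquad\text{in }B(y,3\epsilon).
\end{equation}
Set $w_\epsilon:=\psi_\epsilon w+(1-\psi_\epsilon)\overline w$. It is Lipschitz in $\frac34B$. By Lemma \ref{LemBasic}(v), $|\ell_\epsilon|\lesssim\log(1/\epsilon)$. Together with \eqref{wlocal} and \eqref{wbar}, this shows that, in $\frac34B$,
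\[
|w_\epsilon|\lesssim\log(3/\delta),\qquad|\nabla w_\epsilon-\psi_\epsilon\nabla w|\lesssim\epsilon^{-1}\one_{\{\delta\le2\epsilon\}},
\]
and that $w_\epsilon=\ell_\epsilon+O(1)$ on $\Gamma\cap\frac34B$. By \eqref{divH} and \eqref{layers},
\[
c_*\int\chi w_\epsilon\,d\sigma=-\int H\cdot\nabla(\chi w_\epsilon)=-\int\chi\psi_\epsilon\,H\cdot\nabla w+O(1).
\]
With \eqref{Hw}, we obtain
\[
\Big|\int\chi\log k_\epsilon\,d\sigma\Big|\lesssim1+K.
\]

The positive part of the logarithm is harmless, since by Fubini's theorem
\[
\int\chi\log^+k_\epsilon\,d\sigma\le\int\chi k_\epsilon\,d\sigma\lesssim\mu(B)\lesssim1.
\]
Hence $\int_{\frac12B}\log^+(1/k_\epsilon)\,d\sigma\lesssim1+K$. As $\epsilon\to0$, $k_\epsilon\to k$ $\sigma$-almost everywhere, and we conclude with Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Let $B'$ be a boundary ball such that $4B'\subset2B$. We apply Lemmas \ref{LemCarl} and \ref{LemEntropy} to $2B'$. If $E\subset B'$ and $\sigma(E)>0$, Jensen's inequality gives
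\begin{equation}\label{Jensen}
\frac{\mu(E)}{\mu(2B')}\ge\frac1{\mu(2B')}\int_Ek\,d\sigma\ge\frac{\sigma(E)}{\sigma(2B')}\exp\Big(-C\frac{\sigma(B')}{\sigma(E)}\Big).
\end{equation}

Let $r$ be the radius of $B$. Take a system of dyadic cubes on $\Gamma$ \cite{Ch}, and cover $\Gamma\cap B$ by a bounded number of cubes $Q_0$ that meet $B$ and satisfy $r\lesssim\diam Q_0\le r/100$. By Lemma \ref{LemBasic}(v), $\mu(Q_0)\eqsim\mu(B)$, and $\mu$ is dyadically doubling in $Q_0$, that is, each subcube and its children have comparable masses. By \eqref{Jensen}, there is $c>0$ such that for each dyadic cube $Q\subset Q_0$ and each Borel set $E\subset Q$,
\[
\sigma(E)\ge\tfrac12\sigma(Q)\quad\Longrightarrow\quad\mu(E)\ge c\,\mu(Q).
\]
By the theorem of Coifman and Fefferman (\cite[Lemma 5]{CF}; see \cite[Appendix B]{HM} for the dyadic version), two dyadically doubling measures with this property satisfy both inequalities in \eqref{Ainfty}, with $Q_0$ in place of $B$. We sum over the cubes $Q_0$ and get \eqref{Ainfty}.

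To prove \eqref{density}, we take $\sigma=\cH^d|_\Gamma$. We now know that $\mu=k\sigma$ in $B$, with $0<k<\infty$ almost everywhere. Since $\Gamma$ is rectifiable, almost every $x\in\Gamma\cap B$ is a Lebesgue point of $k$ at which $s^{-d}\sigma(x+s\,\cdot)$ converges weakly, as $s\to0$, to $\cH^d|_P$ for some $d$-plane $P$. Fix such a point, with $0<k(x)<\infty$, and set $u_s:=s^{-\kappa}u(x+s\,\cdot)$.

The $p$-harmonic measure of $u_s$ is $s^{-d}\mu(x+s\,\cdot)$, which converges weakly to $k(x)\cH^d|_P$. By Lemma \ref{LemBasic}(iv), we may apply Lemma \ref{LemComp} to any sequence $u_{s_j}$ with $s_j\to0$. By Lemma \ref{LemLiou}, each limit has the form $c\dist(\cdot,P)^\kappa$. The $p$-harmonic measure of this function is $|\mathbb S^{m-1}|(\kappa c)^{p-1}\cH^d|_P$, so Lemma \ref{LemComp}(c) forces
\[
|\mathbb S^{m-1}|(\kappa c)^{p-1}=k(x).
\]
Thus the whole family $u_s$ converges to $c\dist(\cdot,P)^\kappa$ in $C^1_{loc}(\R^n\sm P)$. The quantity $\delta^{m-1}|\nabla u|^{p-1}$ is invariant under our rescaling, and it equals $(\kappa c)^{p-1}$ for the limit. We take $s=|X-x|$ and obtain \eqref{density}.
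\end{proof}

\section{Proof of Theorem \ref{Main2}}\label{Sconv}

Assume first that $\Gamma$ is uniformly rectifiable. By Lemma \ref{LemCarl}, $g\in CM$. Set $Z:=U/D$. Up to an additive constant,
\[
\log Z=\frac w\kappa+\frac{\log\Theta}{p-m}.
\]
Since $\nabla U=Z\nabla D+D\nabla Z$, \eqref{expD} gives
\[
\delta|\nabla Z|\lesssim(a+g)Z\qquad\text{and}\qquad\big||\nabla U|-Z\big|\lesssim(a+g)Z.
\]
On $B(X,\delta(X)/4)$, we have $Z\eqsim U(X)/\delta(X)$. We take for $c$ the average of $Z$ on this ball, and the Poincar\'e inequality yields
\[
\cO_u(X)^2\lesssim\fint_{B(X,\delta(X)/4)}(a^2+g^2).
\]
By Fubini's theorem, $\cO_u\in CM$.

\medskip

Conversely, let $\Gamma$ be $d$-Ahlfors regular and assume that $\cO_u\in CM$. We follow the blow-up strategy of \cite{DEM,DM2,FL}. For $x\in\Gamma$, $r>0$, and $L>1$, set
\[
T_L(x,r):=\int_{B(x,Lr)\cap\{\delta\ge r/L\}}\cO_u^2\,\delta^{-n}.
\]
We say that $(x,r)$ is $\epsilon$-flat if $d$ is an integer and there is a $d$-plane $P$ such that $|\delta-\dist(\cdot,P)|\le\epsilon r$ in $B(x,r)$. We claim that for each $\epsilon>0$ there is $L$ such that
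\begin{equation}\label{claimflat}
T_L(x,r)\le1/L\quad\Longrightarrow\quad(x,r)\text{ is $\epsilon$-flat.}
\end{equation}

Suppose not, and take counterexamples $(x_j,r_j)$ with $L=j$. We rescale $B(x_j,r_j)$ to the unit ball, normalize $u$, and apply Lemma \ref{LemComp}. The function $\cO_u$ is invariant under these operations, and it converges pointwise outside $\Gamma_\infty$. By Fatou's lemma, $\cO_{u_\infty}=0$ almost everywhere. So $U_\infty:=u_\infty^{1/\kappa}$ has a gradient of locally constant length in $\R^n\sm\Gamma_\infty$. This open set is connected because $d<n-1$, and $U_\infty$ is not constant there. After multiplication by a constant, we may assume that $|\nabla U_\infty|=1$. In particular $\nabla u_\infty\neq0$, so $u_\infty$ is smooth outside $\Gamma_\infty$.

Let $\delta_\infty:=\dist(\cdot,\Gamma_\infty)$. We integrate along a segment that joins $X$ to a nearest point of $\Gamma_\infty$, and get $U_\infty(X)\le\delta_\infty(X)$. Along the integral curve of $-\nabla U_\infty$ that starts at $X$, which has unit speed, $U_\infty$ decreases at unit rate. This curve thus reaches $\Gamma_\infty$ at time $U_\infty(X)$, and so $U_\infty=\delta_\infty$.

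Hence $\delta_\infty$ is differentiable outside $\Gamma_\infty$, and each point has a unique nearest point in $\Gamma_\infty$. By Motzkin's theorem, $\Gamma_\infty$ is convex. Its Hausdorff dimension $d$ is then the dimension of its affine hull, which we identify with $\R^d$. The equation for $u_\infty=\delta_\infty^\kappa$ reads $\diver(\delta_\infty^{1-m}\nabla\delta_\infty)=0$, that is, $\Delta(\delta_\infty^2)=2m$. But
\[
\delta_\infty(x,t)^2=|t|^2+\dist(x,\Gamma_\infty)^2\qquad\text{for }(x,t)\in\R^d\times\R^m.
\]
So $x\mapsto\dist(x,\Gamma_\infty)^2$ is harmonic in $\R^d$. It is nonnegative and has a zero, so it vanishes identically, and $\Gamma_\infty=\R^d$. Then $(x_j,r_j)$ is $\epsilon$-flat for large $j$. This contradiction proves \eqref{claimflat}.

If $X$ belongs to the domain of integration of $T_L(x,r)$, then $\delta(X)/L\le r\le L\delta(X)$ and $|X-x|\le L^2\delta(X)$. So, for a boundary ball $B$ of radius $R$, Fubini's theorem gives
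\[
\int_0^R\int_BT_L(x,r)\,d\sigma(x)\frac{dr}r\le C_L\int_{(L+1)B}\cO_u^2\,\delta^{-m}\le C_L'\,\sigma(B).
\]
By \eqref{claimflat} and Chebyshev's inequality, for every $\epsilon>0$,
\begin{equation}\label{BWGL}
\int_0^R\int_B\one_{\{(x,r)\text{ is not $\epsilon$-flat}\}}\,d\sigma(x)\frac{dr}r\le C_\epsilon\,\sigma(B).
\end{equation}
In particular some pairs are $\epsilon$-flat, so $d$ is an integer. Condition \eqref{BWGL} is the bilateral weak geometric lemma, which implies uniform rectifiability by \cite[Theorem I.2.4]{DS}. The theorem follows. \qed

\appendix

\section{Standard estimates on admissible functions}\label{App}

We prove Lemma \ref{LemBasic}. The arguments are classical; see \cite{EL} and \cite{LN3} for close statements. We use freely the Harnack and Caccioppoli inequalities, the comparison principle, and the local boundedness of subsolutions, all of which are in \cite[Chapter 3]{HKM}.

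Part (i) follows from the interior gradient estimate \cite{Le} and the Harnack inequality in $B(X,\delta(X)/3)\subset2B$.

For (ii), we need two geometric facts. First, by \eqref{volume}, each boundary ball of radius $s$ contains a \emph{corkscrew point}, that is, a point where $\delta\gtrsim s$. Second, by \cite[Lemma 2.1]{DFM1}, if $\delta(X_1),\delta(X_2)\ge s$ and $|X_1-X_2|\le\lambda s$, then some segment joins $B(X_1,s/2)$ to $B(X_2,s/2)$ and stays at distance at least $c(\lambda)s$ from $\Gamma$. This is where $d<n-1$ is used.

Let $X_0$ be a corkscrew point of $\frac12B$, let $X\in\frac{15}8B\sm\Gamma$, and let $x\in\Gamma$ be a point nearest to $X$. We join $X$ to $X_0$ through corkscrew points of the balls $B(x,2^i\delta(X))$, for the integers $i\ge0$ such that $2^i\delta(X)\le r/100$. Each step uses a bounded number of Harnack balls contained in $2B\sm\Gamma$. So there is $\Lambda\lesssim1$ such that
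\begin{equation}\label{chain}
|\log(u/u(X_0))|\le\Lambda\log(3r/\delta)\qquad\text{in }\tfrac{15}8B\sm\Gamma.
\end{equation}
Since $u$ is a nonnegative subsolution in $2B$, \eqref{chain} and \eqref{power} give
\[
\sup_{\frac74B}u\lesssim\Big(\fint_{\frac{15}8B}u^{1/\Lambda}\Big)^\Lambda\le u(X_0)\Big(\fint_{\frac{15}8B}\frac{3r}\delta\Big)^\Lambda\lesssim u(X_0).
\]
Hence $u(X_0)\eqsim M\eqsim\sup_{\frac74B}u$, and (ii) follows from \eqref{chain}.

Because $d>n-p$, the Ahlfors regular set $\Gamma$ is uniformly $p$-thick. The boundary H\"older estimate (see \cite[Chapter 6]{HKM}) then says that $\sup_{B(x,s)}u\lesssim(s/r)^{\gamma_0}\sup_{B(x,r/8)}u$ for $s\le r/8$, whenever $x\in\Gamma$ and $B(x,r/8)\subset\frac74B$. This gives (iii) where $\delta<r/10$, and elsewhere (iii) follows from $\sup_{\frac74B}u\lesssim M$.

We turn to (iv), which can be written $\mu(B)\eqsim r^{n-p}M^{p-1}$. The definition of $\mu$ and the Caccioppoli inequality give
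\[
\mu(B)\lesssim\frac1r\int_{\frac54B}|\nabla u|^{p-1}\lesssim r^{n-p}M^{p-1}.
\]
For the lower bound, let $h$ be the $p$-harmonic function in the whole ball $B$ that equals $u$ on $\partial B$. Then $u\le h\le M$, and the Harnack inequality gives $h\gtrsim h(X_0)\gtrsim M$ in $\frac12B$. By (iii), $h-u\gtrsim M$ in $cB$ for some small $c\gtrsim1$. The Poincar\'e inequality and the monotonicity of $\cF$ for $p\ge2$ yield
\begin{align*}
r^{n-p}M^p\lesssim\int_B|\nabla(h-u)|^p&\lesssim\int_B\big(\cF(\nabla h)-\cF(\nabla u)\big)\cdot\nabla(h-u)\\
&=\int_B(h-u)\,d\mu\le M\mu(B).
\end{align*}

Finally, if $B'$ is as in (v), then $2B'\subset2B$. We apply (ii) to $B$ and to $B'$ at a corkscrew point of $B'$, and get $|\log(\sup_{B'}u/M)|\lesssim\log(r/s)$. Then (v) follows from (iv). \qed

\end{document}
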